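# Global dynamics up to and above the threshold for the focusing NLS with a repulsive Dirac delta potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ikeda and Inui proved that, below the ground-state action, solutions of the mass-supercritical NLS with a repulsive delta potential scatter, blow up, or grow up in infinite time. We exclude grow-up and extend the classification to all $H^1$ data with action slightly above the threshold, for general and for even data, at every frequency. In each time direction the solution scatters, blows up in finite time, or stays near a soliton or a pair of solitons. All nine combinations occur. The proof also covers the nonradial cubic NLS in three dimensions.

## 1. Introduction

### 1.1 Setting

We study
$$i\partial_tu+\tfrac12\Delta u+\gamma\delta_0u+|u|^{p-1}u=0,\qquad u(0)=u_0\in X\subset H^1(\mathbb R^d).\tag{1}$$
Our main case is $d=1$, $p>5$, $\gamma<0$. We also allow the *free equation* $\gamma=0$, with $(d-1)(p-1)\le4<d(p-1)$.

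Fix $\omega>0$ and put $H=-\frac12\Delta-\gamma\delta_0$,
$$N(\varphi)=\|\varphi\|_{p+1}^{p+1},\qquad A(\varphi)=\tfrac12\|\nabla\varphi\|_2^2+|\gamma||\varphi(0)|^2+\omega\|\varphi\|_2^2,$$
$$S=\tfrac12A-\tfrac1{p+1}N,\qquad P(\varphi)=\tfrac12\|\nabla\varphi\|_2^2+\tfrac{|\gamma|}2|\varphi(0)|^2-\tfrac{d(p-1)}{2(p+1)}N(\varphi).$$
Equation (1) is locally well posed, and $S(u)$ and $\|u\|_2$ are conserved on the maximal interval $(-T_-,T_+)$. Forward in time, $u$

- *scatters* if $T_+=\infty$ and $e^{itH}u(t)$ converges in $H^1$;
- *blows up* if $T_+<\infty$, in which case $\|u(t)\|_{H^1}\to\infty$;
- *grows up* if $T_+=\infty$ and $u$ is unbounded in $H^1$ on $[0,\infty)$.

The threshold is
$$m=\inf\{S(\varphi):0\ne\varphi\in X,\ P(\varphi)=0\}=\inf\{S(\varphi):0\ne\varphi\in X,\ A(\varphi)=N(\varphi)\}.\tag{2}$$
Both problems have the same set $\mathcal G$ of minimizers, and $e^{i\omega t}\varphi$ solves (1) for $\varphi\in\mathcal G$.

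A superscript $0$ refers to the free equation. Let $Q$ be the positive radial solution of $-\frac12\Delta Q+\omega Q=Q^p$, so that $m^0=S^0(Q)$. There are four cases [C, FJ, II].

| Case | Parameters | $X$ | $m$ | $\mathcal G$ |
|---|---|---|---|---|
| 1 | $\gamma<0$ | $H^1(\mathbb R)$ | $m^0$ | empty |
| 2 | $\gamma<0$, $\omega\le\gamma^2/2$ | $H^1_{\rm even}(\mathbb R)$ | $2m^0$ | empty |
| 3 | $\gamma<0$, $\omega>\gamma^2/2$ | $H^1_{\rm even}(\mathbb R)$ | in $(m^0,2m^0)$ | $\{e^{i\theta}Q_\gamma\}$ |
| 4 | $\gamma=0$ | $H^1(\mathbb R^d)$ | $m^0$ | $\{e^{i\theta}Q(\cdot-y)\}$ |

Here $Q_\gamma(x)=Q(|x|-y_\omega)$, with an explicit $y_\omega$ that tends to $\infty$ as $\omega\downarrow\gamma^2/2$.

In Cases 1 and 4 let $\kappa=1$ and $\tau_y\psi(x)=\psi(x-y)$. In Cases 2 and 3 let $\kappa=2$ and $\tau_y\psi(x)=\psi(x-y)+\psi(-x-y)$. Thus $m\le\kappa m^0$, with equality except in Case 3. Finally, put
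$$\mathcal G_\delta=\{e^{i\theta}\tau_yQ:\theta\in\mathbb R,\ |y|>1/\delta\}\ \text{ in Cases 1, 2},\qquad \mathcal G_\delta=\mathcal G\ \text{ in Cases 3, 4}.$$

### 1.2 Best previous results

**Below the threshold.** In Cases 1–3, Ikeda and Inui [II] proved scattering if $P(u_0)\ge0$, and blow-up *or grow-up* if $P(u_0)<0$. For the free equation see [AN, FXC]. Recently Yang [Y], for $d=p=3$, and Liu and Yang [LY], for Case 4 with $d\ge2$, excluded grow-up strictly below the threshold.

**At the threshold.** Data with $P>0$ were classified by Ardila and Inui [AI] in Case 1, by Gustafson and Inui [GI1, GI2] in Cases 2 and 3, and in [DR1, CFR] in Case 4. For $P<0$, finite-time blow-up was known under finite variance, or radial symmetry when $d\geq2$; see [CFR, GI1, GI2, In]. Otherwise grow-up remained possible [GI3].

**Above the threshold.** Nakanishi and Schlag [NS] proved a trichotomy and a nine-set decomposition for *radial* solutions of the free 3D cubic equation. Duyckaerts and Roudenko [DR2] gave sufficient conditions for scattering and blow-up of free finite-variance solutions. For $\gamma<0$, moving solitons were constructed in [GIS]. The dynamics above $m$ in Cases 1–3 is stated as an open problem in [GI1, §1.2].

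### 1.3 New results

Both theorems hold in all four cases, with no decay assumption on the data.

**Theorem A.** *For every small $\delta>0$ there is $\varepsilon=\varepsilon(d,p,\gamma,\omega,\delta)>0$ with the following property. If $u_0\in X$ and $S(u_0)<m+\varepsilon$, then exactly one of the following holds.*

- **(S)** *$u$ scatters forward in time.*
- **(B)** *$T_+<\infty$.*
- **(T)** *$T_+=\infty$ and $\operatorname{dist}_{H^1}(u(t),\mathcal G_\delta)<\delta$ for all large $t$.*

*The same holds backward in time. In particular, $u$ does not grow up. All nine combinations of backward and forward behavior occur, however small $\varepsilon$ is.*

**Theorem B.** *Let $u_0\in X$, $S(u_0)\le m$ and $P(u_0)<0$.*

1. *If $S(u_0)<m$, or in Cases 1 and 2, then $T_+$ and $T_-$ are both finite.*
2. *Otherwise at least one of them is finite. If $T_\pm=\infty$, then $\operatorname{dist}_{H^1}(u(t),\mathcal G)\to0$ as $t\to\pm\infty$.*

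Theorem B removes the three grow-up alternatives from both main theorems of [II], and includes the threshold itself. The subcase $S<m$ of Case 4 with $d\ge2$ is due to [Y, LY]. The exceptional solutions in part 2 exist [CFR, GI1]. In Theorem A, $\varepsilon$ is not explicit, and we do not claim asymptotic stability in (T).

We use the solution-dependent virial weight of [Y, LY], symmetrized so that it vanishes at the potential. Their error term is a small multiple of the kinetic energy. This does not suffice at or above the threshold, where $P(u(t))$ can tend to zero.

Our main estimate, Proposition 4, bounds the error by a small multiple of $|P|$ plus $Ce^{-cR}$, for a weight of size $O(R)$. It yields a no-return lemma, which plays the role of the one-pass theorem of [NS]. Its proof uses no modulation or spectral theory, so it also applies when the ground state escapes to infinity.

Constants $c,C>0$ depend only on $d,p,\gamma,\omega$ unless stated otherwise. We freely use the time reversal $u(t)\mapsto\bar u(-t)$.

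## 2. Variational estimates

Put $\alpha=\frac2{p+1}$, $\nu=\frac{d(p-1)}4>1$, $N_*=\frac{2m}{1-\alpha}$, and
$$b(\varphi)=\frac{N(\varphi)}{N_*}-1,\qquad D(\varphi)=A(\varphi)-N_*^{1-\alpha}N(\varphi)^\alpha.$$
Multiplying $\varphi$ by a constant so that $A=N$, we see from (2) that $D\ge0$ on $X$ and that $\mathcal G=\{b=D=0\}$. Direct computation gives
$$A=N_*+2(S-m)+\alpha N_*b,\qquad D=2(S-m)+N_*\big(1+\alpha b-(1+b)^\alpha\big).\tag{3}$$

**Lemma 1.** *Let $0\neq\varphi\in X$ and $\sigma=(1+b)^{-1/\nu}$. Then*
$$m\le S+\frac{\sigma-1}2P-\frac N{p+1}\big(\sigma^\nu-1-\nu(\sigma-1)\big).\tag{4}$$

*(a) If $S\le m$, then $P$ and $-b$ have the same sign, and they vanish exactly when $\varphi\in\mathcal G$.*

*(b) There is $c_0\in(0,1]$ such that on*
$$\mathcal B=\{\varphi\in X:\ b>0,\ S\le m+c_0\min(b,1)^2\}$$
*we have $P\le-cb$, $D\le C\min(b,b^2)$ and $\|\varphi\|_{H^1}^2\le C(1+b)$.*

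*Proof.* The function $\varphi_\sigma=\sigma^{d/4}\varphi(\sigma^{1/2}\cdot)$ has $N(\varphi_\sigma)=N_*$. By (3) and $D\geq0$,
$$m\le S(\varphi_\sigma)=\tfrac\sigma4\|\nabla\varphi\|_2^2+\tfrac{|\gamma|}2\sigma^{1/2}|\varphi(0)|^2+\tfrac\omega2\|\varphi\|_2^2-\tfrac{\sigma^\nu}{p+1}N(\varphi).$$
Since $\sigma^{1/2}\le1+(\sigma-1)/2$, this gives (4).

If $b\ne0$, the bracket in (4) is positive, and (a) follows. If $b=0$ and $S\le m$, then (3) gives $D=0$, so $\varphi\in\mathcal G$.

For $b>0$ we have $\frac{b}{\nu(1+b)}\le1-\sigma\le\frac b{1+b}$, and the bracket in (4) is at least $c(1-\sigma)^2$. Hence
$$\frac{1-\sigma}2P\le S-m-c\,\frac{b^2}{1+b}.$$
As $b^2/(1+b)\ge\frac12\min(b,1)^2$, a small $c_0$ gives $P\le-cb$ on $\mathcal B$. The other two bounds follow from (3). ∎

Fix a coordinate $s=x_k$, and let $x'$ denote the other coordinates. Define the following functions of $s$; for $d=1$ there is no integration:
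$$\rho=\int|\varphi|^2dx',\quad j=\int\operatorname{Im}(\bar\varphi\,\partial_k\varphi)\,dx',\quad n=\int|\varphi|^{p+1}dx',\quad g=\int(|\nabla\varphi|^2+|\varphi|^2)\,dx'.$$
Then $\sqrt\rho\in H^1(\mathbb R)$, and
$$|(\sqrt\rho)'|\le\sqrt g,\qquad|j|\le\sqrt{\rho g},\qquad n\le C\rho^{(p-1)/2}g.\tag{5}$$
The last bound is trivial for $d=1$. For $d\ge2$ it is the Gagliardo–Nirenberg inequality on $\mathbb R^{d-1}$, and it uses $(d-1)(p-1)\le4$.

Let $c_1=\frac12\min(\frac12,\omega)$. By (5), we can fix a constant $h>0$ such that $n\le c_1g$ wherever $\rho<h$. Let $\ell(s)\in[0,\infty]$ be the distance from $s$ to $\{\rho\ge h\}$.

The deficit $D$ controls both the current and the tails.

**Lemma 2.** *Let $\varphi\in X$.*

*(a) $\|j\|_1\le\|\varphi\|_2\sqrt{2D}$.*

*(b) If $0\le b\le1$ and $S\le m+1$, then $\int_{\{\ell>r\}}g\le C(D+e^{-cr})$ for all $r\ge0$.*

*Proof.* (a) Since $|\varphi|\in X$,
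$$\frac12\int_{\{\varphi\neq0\}}\frac{|\operatorname{Im}(\bar\varphi\nabla\varphi)|^2}{|\varphi|^2}=D(\varphi)-D(|\varphi|)\le D(\varphi).$$
Now apply Cauchy–Schwarz.

(b) For an integer $i\ge0$ put $F_i=\int_{\{\ell>i\}}g$ and $\chi=\min(1,(i+1-\ell)_+)$. The function $\chi$ is 1-Lipschitz, and it is even if $\varphi$ is even. So $\chi\varphi\in X$ and $D(\chi\varphi)\ge0$.

We use $x^\alpha-y^\alpha\le x^{\alpha-1}(x-y)$ for $0\le y\le x$, together with $N(\varphi)\ge N_*$. This gives
$$D(\varphi)\ge D(\varphi)-D(\chi\varphi)\ge[A(\varphi)-A(\chi\varphi)]-[N(\varphi)-N(\chi\varphi)].$$
On the right, the delta term is nonnegative and $\{\ell\le i\}$ contributes nothing. The region $\{\ell>i+1\}$ contributes at least $c_1F_{i+1}$. The remaining layer contributes at least $-C(F_i-F_{i+1})$. Therefore
$$F_{i+1}-\frac D{c_1}\le\frac C{C+c_1}\Big(F_i-\frac D{c_1}\Big).$$
Since $F_0\le C$ by (3), iteration proves (b). ∎

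## 3. The weight

The following is the projection–averaging construction of [Y, LY], applied to the symmetrized density. We include a proof, since we need the localized form of (iii). Write $M(s)=\int_{-s}^s\rho$.

**Proposition 3.** *Let $L,R\ge1$. To each $\varphi\in H^1$ and each coordinate one can associate an odd function $a\in C^1(\mathbb R)$, with derivative $w=a'$, and a set $\Sigma\subset\mathbb R$, such that:*

*(i) $|a|\le e^LR\|\varphi\|_2^2$, $0\le w\le1$, and $w=1$ outside $\Sigma$.*

*(ii) If $s\in\Sigma$, then $\rho(s)\le1/R$ and $\int_{s-r}^{s+r}\rho\le4r/R$ for all $r>0$.*

*(iii) $w'\in L^2$ and $\int|w'\rho'|\le CL^{-1}\|\varphi\|_{H^1}\big(\int_\Sigma g\big)^{1/2}$.*

*(iv) If two functions $\varphi_1,\varphi_2$ satisfy $M_1-M_2\in L^2$, then*
$$\|a_1-a_2\|_2\le e^LR\|M_1-M_2\|_2,\qquad\int(a_1-a_2)(M_1-M_2)\ge0.$$

*Proof.* **Step 1: a maximal function.** Let $f(s)=(\rho(s)+\rho(-s))^{1/2}$. Then $M'=f^2$ and $\|f\|_{H^1}\le C\|\varphi\|_{H^1}$. Define
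$$\Theta(s,y)=2\int_0^1(1-\xi)f^2\big(s+\xi(y-s)\big)\,d\xi,\qquad\mu(s)=\sup_y\Theta(s,y).$$
The function $\mu$ is bounded, and $\mu\ge f^2$. It tends to zero at infinity, because $f$ does and $\Theta(s,y)\le2\|f\|_2^2/|y-s|$. Taking $y=s\pm2r$ gives
$$\int_{s-r}^{s+r}f^2\le4r\mu(s).\tag{6}$$

For $s\ne y$ we have $\partial_s\Theta=2(\Theta-f^2(s))/(y-s)$. Moreover, $\sqrt\Theta$ is a value taken by $f$ between $s$ and $y$. Hence
$$|\sqrt\Theta-f(s)|\le|y-s|\,\mathcal Mf'(s),$$
where $\mathcal M$ is the uncentered Hardy–Littlewood maximal operator. It follows that $|\partial_s\Theta|\le4\sqrt\mu\,\mathcal Mf'$. Integrating in $s$ and taking the supremum over $y$, we find that $\mu$ is locally absolutely continuous, with
$$|\mu'|\le4\sqrt\mu\,\mathcal Mf'.\tag{7}$$

**Step 2: one level.** For $\lambda>0$ let $F(s)=\frac{s^2}2-\frac1\lambda\int_0^sM$, and let $\Psi$ be its convex envelope. Then $\Psi$ is even and $C^1$, and it is affine on each component of $\Omega=\{\Psi<F\}$. A point $s$ lies outside $\Omega$ exactly when the tangent to $F$ at $s$ lies below $F$, and then $\Psi'(s)=F'(s)$. By Taylor's formula,
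$$F(y)-F(s)-F'(s)(y-s)=\tfrac12(y-s)^2\big(1-\Theta(s,y)/\lambda\big).$$
Thus $\Omega=\{\mu>\lambda\}$, which is bounded.

On any compact interval, $\Psi'$ is either constant or increases by the increment of $F'$ between the first and last points outside $\Omega$. As $F''\le1$, the function $\Psi'$ is 1-Lipschitz.

So $a_\lambda(s)=s-\Psi'(s)$ is odd, nondecreasing and 1-Lipschitz, and it equals $M/\lambda$ outside $\Omega$. In particular,
$$|a_\lambda|\le\frac{\|\varphi\|_2^2}\lambda,\qquad a_\lambda'=\mathbf 1_{\{\mu>\lambda\}}+\frac{f^2}\lambda\mathbf 1_{\{\mu\le\lambda\}}\quad\text{a.e.}\tag{8}$$

The function $\zeta=F-\Psi\ge0$ has compact support, and it satisfies $\zeta'=a_\lambda-M/\lambda$ and $\zeta(1-a_\lambda')=0$. For two functions $\varphi_1,\varphi_2$, integration by parts gives
$$\int(a_{\lambda,1}-a_{\lambda,2})(\zeta_1-\zeta_2)'=-\int\big[(1-a_{\lambda,2}')\zeta_1+(1-a_{\lambda,1}')\zeta_2\big]\le0.$$
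If $M_1-M_2\in L^2$, then $a_{\lambda,1}-a_{\lambda,2}\in L^2$, and this inequality reads
$$\lambda\|a_{\lambda,1}-a_{\lambda,2}\|_2^2\le\int(a_{\lambda,1}-a_{\lambda,2})(M_1-M_2).\tag{9}$$

**Step 3: averaging.** Put $\lambda_1=1/R$, $\lambda_0=e^{-L}/R$, and
$$a=\frac1L\int_{\lambda_0}^{\lambda_1}a_\lambda\frac{d\lambda}\lambda,\qquad\Sigma=\{\mu<\lambda_1\}.$$
Then (i), (ii) and (iv) follow from (8), (6) and (9).

With $\bar\mu=\min(\max(\mu,\lambda_0),\lambda_1)$, formula (8) gives
$$Lw=\log(\bar\mu/\lambda_0)+f^2(\bar\mu^{-1}-\lambda_1^{-1}).$$
Outside $\Sigma$ we have $w'=0$ a.e. On $\Sigma$ we have $\rho\le f^2\le\mu\le\bar\mu$. There, (7) and (5) give
$$L|w'|\le\frac{|\mu'|+2f|f'|}{\bar\mu}\le\frac{6\,\mathcal Mf'}{\sqrt{\bar\mu}},\qquad|\rho'|\le2\sqrt{\bar\mu g}.$$
Since $\mathcal M$ is bounded on $L^2$, (iii) follows. ∎

## 4. Blow-up and no return

Let $a$ be a fixed odd bounded function, with $w=a'$ bounded and $w'\in L^2$. Put $g_\parallel=\int|\partial_ku|^2dx'$. The localized virial identity for $H^1$ solutions is
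$$\frac d{dt}\int aj=\mathcal V_w(u):=\int w\Big(g_\parallel-\frac{p-1}{p+1}n\Big)+\frac14\int w'\rho'+|\gamma|w(0)\rho(0).\tag{10}$$
For odd $a\in C_c^\infty$ this is standard; see [II, §3.5] for $\gamma<0$, where the condition $a(0)=0$ removes the term containing $\partial_xu(t,0)$. The general case follows by cutoff and mollification in the time-integrated identity, since $\rho'$ is continuous in time with values in $L^2$.

Now let $a_k$ be the weight of Proposition 3 for $u(t)$ and the coordinate $x_k$. Define
$$Z_R(t)=\sum_{k=1}^d\int a_kj_k\,ds,\qquad b(t)=b(u(t)).$$

**Proposition 4.** *There are constants $L,R_0$ such that, if $R\ge R_0$ and $u(t)\in\mathcal B$ on $[t_1,t_2]$, then*
$$|Z_R|\le CR\|u_0\|_2^3\min(b,\sqrt b)\quad\text{on }[t_1,t_2],\tag{11}$$
$$Z_R(t_2)-Z_R(t_1)\le\int_{t_1}^{t_2}\big(-c\,b(t)+Ce^{-cR}\big)\,dt.\tag{12}$$

*Proof.* **The motion of the weight has a favorable sign.** Fix $k$. We have $j\in C_t(L^1\cap L^2)$. The continuity equation $\partial_t\rho+\partial_sj=0$ gives $\partial_tM=-\tilde j$, where $\tilde j(s)=j(s)-j(-s)$.

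Let brackets denote increments from $t$ to $t+\theta$. Then $[M]=-\theta\,\tilde j(t+\theta)+o(\theta)$ in $L^2$. By (iv), $\|[a]\|_2=O(|\theta|)$, so $Z_R$ is continuous. Since $[a]$ is odd, (iv) also gives, as $\theta\downarrow0$,
$$\int[a]\,j(t+\theta)=\frac12\int[a]\,\tilde j(t+\theta)=-\frac1{2\theta}\int[a][M]+o(\theta)\le o(\theta).$$
Applying (10) to the frozen weights $a_k(t)$, we bound the upper right Dini derivative:
$$\overline\partial_t^+Z_R\le\sum_k\mathcal V_{w_k}(u).$$

**The error.** If every $w_k$ is replaced by $1$, this sum equals $2P(u)$. By (i)–(iii) and (5),
$$\overline\partial_t^+Z_R\le2P(u)+C\big(R^{-(p-1)/2}+L^{-1}\big)\sum_k\|u\|_{H^1}\Big(\int_{\Sigma_k}g_k\Big)^{1/2}.\tag{13}$$
We claim that, with constants independent of $L$ and $R$,
$$\|u\|_{H^1}\Big(\int_\Sigma g\Big)^{1/2}\le C(b+e^{-cR}).\tag{14}$$
For $b\ge1$ this follows from $\|u\|_{H^1}^2\le Cb$.

For $b\le1$ we have $\|u\|_{H^1}\le C$, so $\sqrt\rho$ is uniformly $\frac12$-Hölder. Hence $\int_{y-1}^{y+1}\rho\ge c$ whenever $\rho(y)\ge h$. If $s\in\Sigma$, then (ii) with $r=|s-y|+1$ gives $|s-y|\ge cR-1$ for every such $y$. Thus $\ell\ge cR-1$ on $\Sigma$. Lemmas 2(b) and 1(b) now give $\int_\Sigma g\le C(b^2+e^{-cR})$, which proves (14).

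Since $P\le-cb$, we can fix $L$ and $R_0$ so large that (13) and (14) give $\overline\partial_t^+Z_R\le-cb+Ce^{-cR}$. Both $Z_R$ and $b$ are continuous, so (12) follows. Finally, (11) follows from (i) and Lemmas 2(a) and 1(b). ∎

**Lemma 5.** *Let $0<\eta\le\frac12$, $u_0\in X$ and $S(u_0)\le m+c_0\eta^2$.*

*(a) If $b\ge\eta$ on $[t_0,T_+)$, then $T_+<\infty$.*

*(b) If $b\ge\eta$ on $[t_1,t_2]$ and $b(t_1),b(t_2)\le2\eta$, then $\int_{t_1}^{t_2}b\le C\eta\log(1/\eta)$.*

*Proof.* We have $u(t)\in\mathcal B$ whenever $b(t)\ge\eta$. Take $R=C\log(1/\eta)$ with $C$ large. Then the integrand in (12) is at most $-cb$, for a smaller $c$.

In (b), the mass is bounded by (3). So $|Z_R(t_i)|\le CR\eta$, and the claim follows.

In (a), suppose $T_+=\infty$ and put $Y(t)=\int_{t_0}^tb$. Then $Y\to\infty$, and
$$cY-Z_R(t_0)\le|Z_R(t)|\le CR\|u_0\|_2^3\sqrt{Y'}.$$
Thus $Y'\ge c'Y^2$ for all large $t$, with some $c'>0$. This is impossible on a half-line. ∎

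**Lemma 6 (no return).** *For each $\beta\in(0,1]$ there is $\eta=\eta(\beta)\in(0,\beta/2)$ with the following property. Suppose $u_0\in X$, $S(u_0)\le m+c_0\eta^2$, and*
$$t_1<t_2,\qquad b(t_1)\le\eta,\qquad b(t_2)\ge\beta.$$
*Then $b>\eta$ on $[t_2,T_+)$, and $T_+<\infty$.*

*Proof.* Suppose $b$ returns to $\eta$ after $t_2$. Then there is a compact interval $I\ni t_2$ on which $b\ge\eta$, with equality at both ends. It contains a subinterval on which $b$ runs from $\beta/2$ to $\beta$ and stays between these values.

On that subinterval, $\|u\|_{H^1}+\|\partial_tu\|_{H^{-1}}\le C$. By interpolation, $u$ is uniformly Hölder continuous there with values in $L^{p+1}$. So the length of the subinterval is bounded below in terms of $\beta$, and $\int_Ib\ge c(\beta)>0$. For small $\eta$ this contradicts Lemma 5(b).

Hence $b>\eta$ on $[t_2,T_+)$, and Lemma 5(a) applies. ∎

### Proof of Theorem B

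By Lemma 1(a), $b(0)>0$. If $b$ vanished at some time, $u$ would be a standing wave with $b\equiv0$. So $b>0$ throughout.

If $S<m$, then (3) and $D\ge0$ bound $b$ away from zero. Lemma 5(a) then applies in both directions.

Now let $S=m$ and $T_+=\infty$. Lemma 5(a) gives $\liminf_{t\to\infty}b=0$. Lemma 6, applied with every $\beta$, then gives $b(t)\to0$. Lemma 6 applied to the reversed solution, with $\beta=\min(b(0),1)$, gives $T_-<\infty$.

For large $i$, let $t_i$ be the first positive time at which $b=2^{-i}$. Then $t_i\to\infty$, and Lemma 5(b) gives $\int_{t_i}^{t_{i+1}}b\le Ci2^{-i}$. Hence $\int_0^\infty b<\infty$. By Lemmas 2(a) and 1(b),
$$\int_0^\infty\|j_k(t)\|_1\,dt<\infty\qquad(1\le k\le d).$$
The continuity equation gives, for all $t\ge0$ and $r>0$,
$$\int_{|x_k|>2r}|u(t)|^2\le\int_{|x_k|>r}|u_0|^2+\frac1r\int_0^\infty\|j_k\|_1\,dt.$$
So the forward orbit is tight in $L^2$, and it is bounded in $H^1$.

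Every sequence of times tending to $\infty$ therefore has a subsequence along which $u$ converges to some $v\in X$, weakly in $H^1$ and strongly in $L^{p+1}$. Then $N(v)=N_*$. By $D(v)\geq0$ and (3),
$$N_*\le A(v)\le\lim_{t\to\infty}A(u(t))=N_*.$$
Thus the convergence is strong in $H^1$, and $v\in\mathcal G$. This is impossible in Cases 1 and 2. In Cases 3 and 4 it proves $\operatorname{dist}(u(t),\mathcal G)\to0$. Time reversal completes the proof. ∎

## 5. A one-sided scattering bound

Let $W(I)=L^q(I;L^{p+1})$, where $q=\frac{2(p-1)(p+1)}{4-(d-2)(p-1)}$, and let $\mathcal N(u)=|u|^{p-1}u$. Given data $\varphi_n$, we write $u_n$ for the corresponding solutions of (1).

### 5.1 Known results used

**(K1) Strichartz estimates and stability** ([BV, §3], [II, §§3.1, 3.3], [FXC, §4]). The usual dispersive estimates hold for $e^{-itH}$, and $\|e^{-itH}\varphi\|_{W(\mathbb R)}\le C\|\varphi\|_{H^1}$. A solution scatters forward if and only if $u\in W(0,T_+)$. In that case $N(u(t))\to0$, and for $d=1$ also $u\in L^{p-1}(\mathbb R_+;L^\infty)$.

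Let $I=[0,T]$ or $[0,\infty)$. Suppose $\varphi_n$ is bounded in $H^1$, $v_n\in C(I;H^1)$ is bounded in $W(I)$, and
$$\Big\|v_n-e^{-itH}\varphi_n-i\int_0^te^{-i(t-t')H}\mathcal N(v_n(t'))\,dt'\Big\|_{W(I)}\to0.\tag{15}$$
Then $u_n$ exists on $I$ for large $n$, and $\|u_n-v_n\|_{W(I)}\to0$. In particular, the set of forward-scattering data is open.

**(K2) Profiles** ([BV, Theorem 2.1], [II, §§3.2–3.4], [FXC, §§5–6]). After passing to a subsequence, a bounded sequence $\varphi_n$ in $H^1$ has an at most countable family of profiles $(t_n,x_n,\psi)$. For each of them, $t_n\equiv0$ or $t_n\to\pm\infty$; $x_n\equiv0$ or $|x_n|\to\infty$; and
$$(e^{-it_nH}\varphi_n)(\cdot+x_n)\rightharpoonup\psi\quad\text{in }H^1.$$
The associated nonlinear profile $U$ solves (1) if $x_n\equiv0$, and the free equation otherwise. It satisfies $U(0)=\psi$ if $t_n\equiv0$. It has scattering state $\psi$ at $\mp\infty$ if $t_n\to\pm\infty$.

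If every nonlinear profile scatters in both directions, then $\limsup_n\|u_n\|_{W(\mathbb R)}<\infty$. This is the approximation by a sum of nonlinear profiles in [II, §3.4] and [FXC, §6]. Apart from boundedness, the threshold hypotheses there serve only to show that each profile scatters.

**(K3) Scattering for $S\le m$.** Let $u_0\in X$ and $b(u_0)<0$. If $S(u_0)<m$, then $u$ scatters in both directions [II, AN, FXC]. If $S(u_0)=m$, then $u$ scatters in at least one direction. This is [AI], [GI2], [GI1] and [CFR] in Cases 1, 2, 3 and 4 respectively.

Two remarks connect this formulation with the cited ones. First, by Lemma 1(a), $b<0$ is equivalent to $P>0$ for nonzero data with $S\leq m$.

Second, the threshold theorems prescribe the mass as well as the action. The function $\omega\mapsto m(\omega)$ is $C^1$. Its derivative is $\frac12\|Q_\gamma\|_2^2$ in Case 3 and $\frac\kappa2\|Q\|_2^2$ otherwise; Cases 2 and 3 match at $\omega=\gamma^2/2$ because $y_\omega\to\infty$. If $S(u_0)=m$ and $\frac12\|u_0\|_2^2=m'(\omega)$, the threshold theorems apply. For any other mass, $u_0$ lies strictly below the threshold of a nearby frequency.

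### 5.2 Splitting and the far field

Let $v_n\in X$ be bounded, with $v_n(\cdot+x_n)\rightharpoonup\psi$. Put $\psi_n=\psi$ if $x_n\equiv0$, and $\psi_n=\tau_{x_n}\psi$ if $|x_n|\to\infty$. Then $\psi_n\in X$. Weak convergence and the Brezis–Lieb lemma, used at both $\pm x_n$ in the even cases, give
$$A(v_n)=A(\psi_n)+A(v_n-\psi_n)+o(1),\qquad N(v_n)=N(\psi_n)+N(v_n-\psi_n)+o(1).\tag{16}$$
Moreover, as $|y|\to\infty$,
$$A(\tau_y\psi)\to\kappa A^0(\psi),\qquad N(\tau_y\psi)\to\kappa N(\psi).\tag{17}$$

The next lemma is a variant of [BV, Proposition 3.4].

**Lemma 7.** *Let $I=[0,T]$ or $[0,\infty)$, and let $U\in C(I;H^1)\cap W(I)$ solve the free equation. Suppose $|x_n|\to\infty$ and $\varphi_n=\tau_{x_n}U(0)+o(1)$ in $H^1$. Then $u_n$ exists on $I$ for large $n$, and $\|u_n-\tau_{x_n}U\|_{W(I)}\to0$.*

*Proof.* In Case 4 this follows from (K1) and translation invariance. So let $d=1$. For $\psi\in H^1$ we claim that
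$$E_n\psi:=e^{-itH}\tau_{x_n}\psi-\tau_{x_n}e^{-itH^0}\psi\to0\quad\text{in }W(\mathbb R).\tag{18}$$
The operators $E_n:H^1\to W(\mathbb R)$ are uniformly bounded, so we may take $\psi$ in the Schwartz class.

For fixed $t$, Duhamel's formula bounds $\|E_n\psi(t)\|_{H^{-1}}$ by
$$C\int_{|t'|\le|t|}\big|(e^{-it'H^0}\psi)(-x_n)\big|\,dt',$$
which tends to zero. As $E_n\psi(t)$ is bounded in $H^1$, it tends to zero in $L^{p+1}$. The dispersive and Sobolev estimates bound its $L^{p+1}$ norm by $C_\psi\langle t\rangle^{-\frac{p-1}{2(p+1)}}\in L^q(\mathbb R)$. Dominated convergence proves (18).

Take $v_n=\tau_{x_n}U$. By Minkowski's inequality, the norm in (15) is at most
$$o(1)+\int_I\Big(\|E_n\mathcal N(U(t'))\|_{W(\mathbb R)}+C\big\|\tau_{x_n}\mathcal N(U(t'))-\mathcal N(\tau_{x_n}U(t'))\big\|_{H^1}\Big)dt'.$$
The integrand tends to zero for each $t'$. For the second term, this follows by approximating $U(t')$ by compactly supported functions. The integrand is dominated by $C\|U\|_\infty^{p-1}\|U\|_{H^1}\in L^1(I)$. So (K1) applies. ∎

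### 5.3 The bound

**Proposition 8.** *For each $\eta>0$ there are $\varepsilon_1>0$ and $K<\infty$ such that, if $u_0\in X$, $S(u_0)\le m+\varepsilon_1$ and $b(u_0)\le-\eta$, then*
$$\min\big(\|u\|_{W(-T_-,0)},\ \|u\|_{W(0,T_+)}\big)\le K.$$

*Proof.* Otherwise there are $\varphi_n\in X$ with $\limsup S(\varphi_n)\le m$ and $b(\varphi_n)\le-\eta$ for which both norms tend to infinity. By (3), $\limsup A(\varphi_n)<N_*$. From $D\ge0$ we also have
$$v\in X,\ A(v)<N_*\quad\Longrightarrow\quad N(v)\le A(v),\quad b(v)<0,\quad S(v)\ge\tfrac{1-\alpha}2A(v).\tag{19}$$

Apply (K2) and consider one profile. Define $\psi_n$ as in §5.2, for $v_n=e^{-it_nH}\varphi_n$. Put
$$\phi_n=e^{it_nH}\psi_n,\qquad r_n=\varphi_n-\phi_n\in X.$$
The linear flow preserves $A$, so (16) gives $A(\varphi_n)=A(\phi_n)+A(r_n)+o(1)$. The functional $N$ splits in the same way. For $t_n\equiv0$ this is (16), and for $|t_n|\to\infty$ it holds because $\|\phi_n\|_{p+1}\to0$ by dispersion and density.

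The limit $S_\infty=\lim S(\phi_n)$ exists. Applying (19) to $r_n$ gives
$$S_\infty+c\limsup\|r_n\|_{H^1}^2\le m.\tag{20}$$
Let $U$ be the nonlinear profile.

- If $x_n\equiv0$, then $S(U)=S_\infty$ and $A(\psi)<N_*$.
- If $|x_n|\to\infty$, then by (17), $S^0(U)=S_\infty/\kappa$ and $A^0(\psi)<N_*/\kappa\le N_*^0$.

Since $m\le\kappa m^0$, the solution $U$ lies at or below the threshold of its own equation, and strictly below it if $S_\infty<m$. It also has $b<0$, for its own equation, at some time. This follows from (19) if $t_n\equiv0$, and from $N(U(t))\to0$ otherwise.

If $S_\infty<m$ for every profile, then (K3) and (K2) bound $\|u_n\|_{W(\mathbb R)}$, a contradiction. So some profile has $S_\infty=m$. For this profile, (20) gives $r_n\to0$ in $H^1$.

If $|t_n|\to\infty$, then $e^{-itH}\varphi_n\to0$ in $W$ on one of the two half-lines; here we use (18) when $|x_n|\to\infty$ and $\gamma<0$. By (K1) with $v_n=0$, the sequence $u_n$ is bounded in $W$ on that half-line.

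If $t_n\equiv0$, then by (K3), $U$ scatters in at least one direction. On that half-line $u_n$ is again bounded in $W$, by (K1) with $v_n=U$ or by Lemma 7.

Both conclusions contradict the choice of $\varphi_n$. ∎

## 6. Proof of Theorem A

### 6.1 The trichotomy

**Lemma 9.** *For each $\delta>0$ there is $\beta\in(0,\frac12]$ such that $\varphi\in X$, $S(\varphi)\le m+\beta$ and $|b(\varphi)|\le\beta$ imply $\operatorname{dist}_{H^1}(\varphi,\mathcal G_\delta)<\delta$.*

*Proof.* Let $v_n\in X$ satisfy $\limsup S(v_n)\le m$ and $b(v_n)\to0$. It suffices to show that a subsequence approaches $\mathcal G_\delta$.

By (3) and $D\geq0$, both $A(v_n)$ and $N(v_n)$ tend to $N_*$. By Lions' vanishing lemma, along a subsequence $v_n(\cdot+x_n)\rightharpoonup\psi\ne0$, with $x_n\equiv0$ or $|x_n|\to\infty$.

Let $\vartheta=\lim N(\psi_n)/N_*\in(0,1]$. Applying $D\ge0$ to both pieces in (16) gives $1\ge\vartheta^\alpha+(1-\vartheta)^\alpha$, so $\vartheta=1$. Hence $A(\psi_n)\to N_*$ and $v_n-\psi_n\to0$ in $H^1$.

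If $x_n\equiv0$, then $\psi\in\mathcal G$. So we are in Case 3 or 4, and $\psi\in\mathcal G_\delta$.

If $|x_n|\to\infty$, then (17) gives $A^0(\psi)=N(\psi)$ and $S^0(\psi)=m/\kappa\le m^0$. By (2), equality holds and $\psi=e^{i\theta}Q(\cdot-y)$. This excludes Case 3, and in the other cases $\psi_n\in\mathcal G_\delta$ for large $n$. ∎

Given $\delta$, take $\beta$ from Lemma 9, then $\eta=\eta(\beta)$ from Lemma 6, and then $\varepsilon_1,K$ from Proposition 8. Let
$$0<\varepsilon\le\min(\beta,c_0\eta^2,\varepsilon_1).$$
Suppose $S(u_0)<m+\varepsilon$, $T_+=\infty$, and $u$ does not scatter forward.

For all large $t$, both $\|u\|_{W(0,t)}$ and $\|u\|_{W(t,\infty)}$ exceed $K$. Proposition 8, applied to the datum $u(t)$, gives $b(t)>-\eta$.

By Lemma 5(a), $b(t_1)<\eta$ for some $t_1\geq0$. Since $T_+=\infty$, Lemma 6 gives $b(t)<\beta$ for all $t>t_1$.

Thus $|b(t)|\le\beta$ for all large $t$, and Lemma 9 gives (T). For small $\delta$ the three alternatives are exclusive, since $N(u(t))\to0$ in (S) and $\liminf N(u(t))>0$ in (T).

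### 6.2 All nine combinations occur

Let $\mathcal U=\{\varphi\in X:S<m+\varepsilon,\ b<\eta\}$. By (3) and Lemma 6, a datum in $\mathcal U$ has forward type (B) exactly when
$$b(t)>\beta\quad\text{for some }t>0.\tag{21}$$
So types (S) and (B) are both open in $\mathcal U$. Consequently, *a path in $\mathcal U$ from type (S) to type (B) contains a datum of type (T).* The same holds backward in time.

**Cases 3 and 4.** Let $\Phi=Q_\gamma$ or $Q$, respectively. Consider
$$u_0=\lambda e^{i\xi|x|^2/2}\Phi\in\mathcal U,\qquad\lambda>0.$$

*Claim. If $\xi>0$, then $u$ scatters forward when $\lambda\le1$, and blows up backward when $\lambda\ge1$.*

We follow an idea of [DR2]. Put $z(t)=\||x|u(t)\|_2$ and $v=e^{-iz'|x|^2/(2z)}u$. Then $v(0)=\lambda\Phi$, $z'(0)=\xi z(0)$, and $\|\nabla v\|_2^2=\|\nabla u\|_2^2-z'^2$. The virial identity $(z^2)''=4P(u)$ gives
$$S(v)=S(u_0)-\tfrac14z'^2,\qquad zz''=2P(v),\qquad b(v)=b(u).$$

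Allow either sign of $\xi$, and suppose first that $\xi(1-\lambda)>0$. Then $S(v(0))<m$. As long as $S(v)<m$, Lemma 1(a) shows that $b$ does not vanish and that $z''$ has the sign of $\xi$. So $|z'|$ increases and $S(v)$ decreases, and this situation persists on $[0,T_+)$. Letting $\lambda\to1$ and using continuous dependence, we obtain
$$\xi z''\ge0\ \text{ and }\ \xi b\le0\ \text{ on }[0,T_+),\qquad\text{whenever }\xi\neq0,\ \xi(1-\lambda)\ge0.$$

If $\xi<0$ and $\lambda\ge1$, then $z'\le z'(0)<0$, so $T_+<\infty$. Time reversal gives the blow-up part of the claim.

If $\xi>0$ and $\lambda\le1$, then $b\le0$, so $u$ is forward global and bounded. Also $z\to\infty$, and $z'$ is nondecreasing and bounded. Since $(z'^2)'=4P(v)z'/z$, it follows that $\liminf_{t\to\infty}P(v)=0$.

The function $S(v)\le m$ is nonincreasing, and it is not identically $m$. Otherwise $z''\equiv0$, so $v(t)\in\mathcal G$ for all $t\geq0$. As $v$ is even, this would force $|v|=\Phi$ and make $z$ constant.

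By (4), $(\sigma-1)P(v)$ is therefore bounded below by a positive constant for large $t$. So $\limsup\sigma=\infty$, that is, $\liminf N(u(t))=0$. This excludes (T) and proves the claim.

Choose $\lambda_-<1<\lambda_+$ close to $1$, and then $\xi>0$ small. The paths
$$\Gamma_\xi(\lambda)=\lambda e^{i\xi|x|^2/2}\Phi,\qquad\Gamma_0(\lambda)=\lambda\Phi,\qquad\lambda_-\le\lambda\le\lambda_+,$$
lie in $\mathcal U$, and their endpoints have $S<m$. We write types as (backward, forward).

- By (K3) and Theorem B, the endpoints of each path have types (S,S) and (B,B).
- By the claim, $\Gamma_\xi(1)$ has type (B,S).
- On $[\lambda_-,1]$ the forward type of $\Gamma_\xi$ is always (S), so type (T,S) occurs there.
- On $[1,\lambda_+]$ its backward type is always (B), so type (B,T) occurs there.
- Time reversal gives (S,B), (S,T) and (T,B).
- The path $\Gamma_0$ contains a datum of forward type (T). Being real, it has type (T,T).

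**Cases 1 and 2.** Take these two paths for the free equation with $d=1$, and apply $\tau_y$ with $y$ large. Here $m=\kappa m^0$. By (17), if $\lambda_\pm-1$ and $\xi$ were chosen small enough, the new paths lie in $\mathcal U$. Their endpoints have $S<m$, with the same signs of $b$ as before.

It remains to check that the claim persists for all large $y$, uniformly in $\lambda$. By compactness, it suffices to consider $y_n\to\infty$ and $\lambda_n\to\lambda$, with all $\lambda_n\le1$ or all $\lambda_n\ge1$. Let $U$ be the free solution with datum $\Gamma_\xi(\lambda)$.

In the first situation, Lemma 7 on $[0,\infty)$ gives forward scattering for large $n$.

In the second, $U$ blows up backward, so $b^0(U)>2$ on some compact interval of negative times. Lemma 7 with time reversed, together with (17), shows that $b(u_n(t))>\beta$ at some negative time for large $n$. By (21), $u_n$ blows up backward.

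The list above therefore applies in Cases 1 and 2 as well. This completes the proof of Theorem A. ∎
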